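\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\rR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
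\newcommand{\tT}{\mathcal{T}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\conv}{\rightsquigarrow}
\renewcommand{\d}{\partial}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Homogenisation for the generalised KPZ equation with measurable coefficients in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalised KPZ equation, which contains the generalised parabolic Anderson model, on a torus of any dimension. The operator is in divergence form, and its coefficients are only bounded, measurable and uniformly elliptic. The noise is Gaussian and may be arbitrarily close to critical, subject to a decorrelation condition that excludes variance blow-up. We show that the equation can be renormalised by deterministic counterterms that are local in the solution, and that the renormalised solution is continuous under $H$-convergence of the coefficients. In particular, homogenisation and renormalisation commute in every stationary ergodic medium independent of the noise, with no mixing or regularity assumption.

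The proof is a renormalisation group argument in which caloric functions of the operator take the place of Taylor polynomials. Its only regularity input is the De Giorgi--Nash--Moser theory.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the singular stochastic PDE formally given by
\begin{equation}\label{e:formal}
\d_t u=\div(a\nabla u)+h(u)\,\nabla u\cdot q\nabla u+g(u)\,\xi-\infty\;,\qquad (t,x)\in\R^+\times\T^d,
\end{equation}
and the dependence of its solution on the matrix fields $a$ and $q$. For $h=0$ it is the generalised parabolic Anderson model (gPAM). Chen, Fehrman and Xu \cite{CFX} proved that homogenisation and renormalisation commute for the gPAM with white noise on $\T^2$ and a regular periodic coefficient. They singled out random media as a much harder problem. We show that commutation is a general fact. It holds up to the critical regularity of the noise, and along every sequence of coefficients for which the deterministic problem homogenises.

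We write $z=(t,x)$, and $Q_r(z)$ for the open ball in the parabolic distance $|z|=\max(|t|^{1/2},|x|_\infty)$. Objects on $\R\times\T^d$ are viewed as periodic objects on $\R^{1+d}$. For a test function $f$ we set $f_{(r)}(t,x)=r^{-d-2}f(t/r^2,x/r)$.

\begin{assumption}\label{a:coeff}
The functions $g,h:\R\to\R$ are smooth. For a fixed $\lambda>0$, the pair $(a,q)$ belongs to the set $\aA$ of measurable fields of $d\times d$ matrices on $\R\times\T^d$ such that $q$ is symmetric, $|a|,|q|\le\lambda^{-1}$, and $p\cdot ap\ge\lambda|p|^2$ for all $p\in\R^d$.
\end{assumption}

Let $\mathrm{cor}_r(w,w')$ be the maximal correlation between the $\sigma$-algebras generated by the restrictions of $\xi$ to $Q_r(w)$ and to $Q_r(w')$.

\begin{assumption}\label{a:noise}
The noise $\xi$ is a centred stationary Gaussian distribution on $\R\times\T^d$. There are $\alpha\in(0,1]$ and $\beta>4-4\alpha$ such that
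\begin{equation}\label{e:noise}
\E|\xi(f_{(r)})|^2\lesssim r^{2\alpha-4}\;,\qquad \frac1{|Q_R|}\int_{Q_R(w)}\mathrm{cor}_r(w,w')\dd w'\lesssim\Big(\frac rR\Big)^\beta,
\end{equation}
uniformly over $0<r\le R\le1$ and over $f$ in bounded subsets of $\cC_c^\infty$.
\end{assumption}

Thus $\xi$ has regularity just below $\alpha-2$, and $\alpha>0$ is the subcriticality condition. The assumption holds for spatial white noise in $d=2,3$, and for space-time white noise in $d=1$. In $d\ge2$ it holds for coloured noises with every $\alpha\in(0,1)$. For fractional derivatives of space-time white noise in $d=1$ it reads $\alpha>\frac14$, the known threshold for variance blow-up \cite{HaiVar}. See Appendix~\ref{sec:H} for these examples.

Fix a mollifier $\varrho\in\cC_c^\infty(Q_1(0))$ with integral one, and let $\xi^\delta=\varrho_{(\delta)}*\xi$ for $\delta\in(0,1]$. The regularised equation is
\begin{equation}\label{e:reg}
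\d_t u^\delta=\div(a\nabla u^\delta)+h(u^\delta)\,\nabla u^\delta\cdot q\nabla u^\delta+g(u^\delta)\,\xi^\delta-C^\delta(u^\delta)\;,
\end{equation}
with a counterterm of the form
\begin{equation}\label{e:counter}
C^\delta(u)=\sum_{P}P(u)\,\Big(b_P^\delta(z)+c_P^\delta(z)\cdot\nabla u+\wt c_P^{\,\delta}(z)\cdot a\nabla u\Big)\;.
\end{equation}
Here $P$ runs over a finite set of monomials in $g$, $h$ and their derivatives, and this set does not depend on $(a,q,\delta)$. A solution of \eqref{e:reg} means a H\"older continuous weak solution with square integrable gradient.

We call a function $a$-caloric if it is a weak solution of $\d_t\phi=\div(a\nabla\phi)$, and adjoint $a$-caloric if $-\d_t\phi=\div(a^\sT\nabla\phi)$.

\begin{defn}\label{d:H}
We write $(a_i,q_i)\to(a,q)$ in $\aA$ if the following holds on every open set, whenever $\phi_i\to\phi$ locally uniformly.
\begin{enumerate}
\item If the $\phi_i$ are $a_i$-caloric, then $a_i\nabla\phi_i\rightharpoonup a\nabla\phi$. If they are adjoint $a_i$-caloric, then $a_i^\sT\nabla\phi_i\rightharpoonup a^\sT\nabla\phi$.
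\item If the $\phi_i$ are $a_i$-caloric, then $\nabla\phi_i\cdot q_i\nabla\phi_i\to\nabla\phi\cdot q\nabla\phi$ as distributions.
\end{enumerate}
\end{defn}

The first condition is the local form of parabolic $G$- or $H$-convergence \cite{ZKO}. The second identifies the limit of the quadratic term. It follows from the first when $q_i$ and $q$ are the symmetric parts of $a_i$ and $a$.

Solutions may blow up, and we write $T(u)$ for the lifetime of $u$. We say that $u_i\to u$ \emph{in probability up to blow-up} if, for all $T,r>0$,
\[
\P\Big(T<T(u)\,,\ \text{and either } T(u_i)\le T\text{ or }\|u_i-u\|_{L^\infty([0,T]\times\T^d)}>r\Big)\to0\;.
\]
Let $\theta_0=\theta_0(d,\lambda)$ be the De Giorgi--Nash exponent, recalled in \eqref{e:DGN}. Our main result is the following.

\begin{thm}\label{thm:main}
Let Assumptions~\ref{a:coeff} and~\ref{a:noise} hold, and fix $0<\theta<\frac12\min(\alpha,\theta_0)$. For every $(a,q)\in\aA$ and $\delta\in(0,1]$ there are smooth deterministic functions $b_P^\delta,c_P^\delta,\wt c_P^{\,\delta}$, independent of $g$ and $h$, with the following properties.
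\begin{enumerate}
\item \emph{(Renormalisation.)} For every initial condition in $\cC^\theta(\T^d)$, equation \eqref{e:reg} has a unique maximal solution $u^\delta[a,q]$. As $\delta\to0$, it converges in probability up to blow-up to a limit $u^0[a,q]$ that does not depend on $\varrho$. The lifetime of the limit is almost surely positive, and it is finite only if the $\cC^\theta$ norm is unbounded.
\item \emph{(Homogenisation.)} Let $(a_i,q_i)\to(a,q)$ in $\aA$, and let the initial conditions converge in $\cC^\theta$. Let $\delta_i\in[0,1]$ satisfy either $\delta_i\equiv\delta$ or $\delta_i\to\delta=0$. Then $u^{\delta_i}[a_i,q_i]\to u^\delta[a,q]$ in probability up to blow-up.
\item \emph{(Covariance.)} A space-time translation of $(a,q)$ translates $b_P^\delta,c_P^\delta,\wt c_P^{\,\delta}$ in the same way. In particular, these functions are constant if $a$ and $q$ are constant.
\end{enumerate}
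\end{thm}

\begin{proof}
We use the deterministic Theorem~\ref{thm:det} and the stochastic Theorem~\ref{thm:stoch}, which are proved below. The latter provides the counterterms and the third claim. It also attaches to each $(a,q,\delta)$ an enhanced noise of random size $M$ with $\E M\le1$. In the setting of the second claim, the enhanced noises converge along every subsequence on which the sizes $M_i$ are bounded. Such a subsequence may depend on the realisation of $\xi$.

First take $(a_i,q_i)=(a,q)$ and $\delta_i=1/i$. By Fatou's lemma, such a subsequence exists almost surely. Along it, the local solutions for $\delta=0$ given by Theorem~\ref{thm:det} are limits of solutions of \eqref{e:reg}, provided the time step is small enough. The values at the end of a step are bounded in $\cC^{3\theta/2}$, so they converge in $\cC^\theta$. The same statement therefore holds for finite concatenations of steps. Hence any two concatenations agree where both are defined, and we let $u^0$ be their union. While the $\cC^\theta$ norm stays bounded on a bounded time interval, the steps can be taken of equal length. This gives the blow-up criterion.

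Now take a general sequence, a realisation, and $T<T(u^\delta[a,q])$. Along a subsequence with bounded $M_i$, cover $[0,T]$ by finitely many sufficiently short steps and apply Theorem~\ref{thm:det} on each. This gives uniform convergence on $[0,T]$ along that subsequence. So if $\Omega_i$ is the event in the definition of convergence, then $\one_{\Omega_i}\one_{M_i\le R}\to0$ almost surely for every $R$. Thus $\limsup_i\P(\Omega_i)\le1/R$. This proves the second claim, and with it the first.
\end{proof}

The main application is to random media. Let $(\mathsf a,\mathsf q)$ be a bounded random field on $\R^{1+d}$ that is stationary and ergodic under space-time shifts and independent of $\xi$. Assume that $\mathsf a$ is uniformly elliptic and $\mathsf q$ is symmetric. Time-independent fields are allowed. Set $(a_\eps,q_\eps)(t,x)=(\mathsf a,\mathsf q)(t/\eps^2,x/\eps)$ for $x\in[0,1)^d$, and extend periodically. Let $\Phi=\mathrm{id}+\nabla\chi$, where $\chi$ is the corrector, and let
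\[
\bar a=\E[\mathsf a\Phi]\;,\qquad\bar q=\E[\Phi^\sT\mathsf q\,\Phi]\;.
\]
We choose $\lambda$ so that all these pairs lie in $\aA$.

\begin{cor}\label{cor:ergodic}
For almost every medium, $u^\delta[a_\eps,q_\eps]\to u^0[\bar a,\bar q]$ in probability up to blow-up along every sequence $(\eps,\delta)\to(0,0)$, where $\delta=0$ is allowed. Both iterated limits exist and equal $u^0[\bar a,\bar q]$. The same holds for measurable periodic media.
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:main} with Lemma~\ref{lem:ergodic}.
\end{proof}

The result has the following limitations.
\begin{enumerate}
\item It is qualitative, like the hypothesis on the coefficients. We give no rate, and we do not study the flux of the solution at $\delta=0$.
\item Convergence holds up to the lifetime of the limit, and we do not prove global existence. For constant coefficients see \cite{SS}.
\item We treat scalar equations with function-valued solutions, so $\phi^4$ models are not covered. The medium is independent of the noise.
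\end{enumerate}

For constant coefficients, singular SPDEs were solved in \cite{Hai14,GIP}, and the full subcritical regime was reached in \cite{BHZ,CH,BCCH}. For regular variable coefficients, Singh \cite{Singh} treated individual equations, and Broux, Singh and Steele \cite{BSS} treated the full subcritical regime. These works freeze the coefficients, so their bounds are not uniform in a homogenisation limit. Clozeau and Singh \cite{CS} allow coefficients correlated with the noise for two-dimensional equations. Other recent non-translation-invariant results concern Wick renormalised equations on rough spaces \cite{CY} and linear Anderson models \cite{FMM}.

Homogenisation of renormalised equations began with the $\phi^4_2$ and $P(\phi)_2$ models \cite{HS23,CX23} and the two-dimensional gPAM \cite{CFX}. The closest works are the frameworks of Chen and Xu \cite{CX24} and of Hairer and Singh \cite{HS25}. Both concern regular periodic coefficients and both treat $\phi^4_3$. The second also treats \eqref{e:formal} with spatial white noise in $d=2$, and its stochastic estimates are done by hand for each equation. These works, like \cite{CFX}, give finer information than ours in their setting. To our knowledge, Theorem~\ref{thm:main} is new in the full subcritical regime even for smooth periodic media, and its first part is new for a single measurable coefficient.

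The organisation of the proof by effective forces comes from the renormalisation group approach of Kupiainen \cite{Kup,KM} and the flow approach of Duch \cite{Duch}. Chandra and Ferdinand \cite{CF} extended the latter to the generalised KPZ equation. Using solutions of the homogeneous equation in place of polynomials is a familiar idea in homogenisation since Avellaneda and Lin \cite{AL}. Lemma~\ref{lem:entropy} is a parabolic variant of the approximation argument of Bebendorf and Hackbusch \cite{BH}. For deterministic equations with quadratic gradient terms under $H$-convergence, see \cite{BBM}. The new ingredients here are the norms of Section~\ref{sec:setup} and the localisation result, Proposition~\ref{prop:loc}.

\subsection*{Remarks on the counterterms}

The counterterm \eqref{e:counter} is local in $u$. Like the Wick counterterm in \cite{CFX}, its coefficients depend on $z$ and are non-local functionals of $(a,q)$. The description through jets of $a$ in \cite{Singh,BSS} has no meaning for measurable coefficients. The derivative of $u$ enters \eqref{e:counter} only through the gradient and the flux, each multiplied by a smooth function. Both quantities are stable under $H$-convergence.

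For constant coefficients, our counterterms are characterised by a condition of BPHZ type, see Remark~\ref{rmk:BPHZ}. For the two-dimensional gPAM this gives the usual solution. We do not work out the dictionary with regularity structures in general. For the flow approach this is done in \cite{BM}.

\subsection*{Notations and classical estimates}

We write $\hH=\d_t-\div(a\nabla\,\cdot\,)$ and $\hH^*$ for its adjoint. For a set $E$, $Q_r(E)$ is its open $r$-neighbourhood. The symbol $\avg$ denotes an arithmetic mean, and $\D$ a Fr\'echet derivative. Constants in $\lesssim$ never depend on $(a,q)\in\aA$, on $\delta$, or on the scales.

We use two classical facts \cite{Moser,Aronson}, which also hold for $\hH^*$. The first combines the De Giorgi--Nash--Moser estimate with the Caccioppoli and Poincar\'e inequalities. There is $\theta_0\in(0,1]$ such that, if $H$ is caloric on $Q_R(z)$ and $r\le R/4$, then
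\begin{equation}\label{e:DGN}
\osc_{Q_r(z)}H+\Big(r^{-d}\!\int_{Q_r(z)}\!|\nabla H|^2\Big)^{\frac12}\lesssim\Big(\frac rR\Big)^{\theta_0}\min\Big\{\osc_{Q_R(z)}H\,,\Big(R^{-d}\!\int_{Q_R(z)}\!|\nabla H|^2\Big)^{\frac12}\Big\}\;.
\end{equation}
The second concerns the fundamental solution $\Gamma(z,z')$ on $\R^{1+d}$. Away from the diagonal it is caloric in $z$ and adjoint caloric in $z'$. It vanishes for $t\le t'$. For $t>t'$ it has integral one in each space variable, and
\begin{equation}\label{e:Aronson}
0\le\Gamma(z,z')\lesssim(t-t')^{-\frac d2}e^{-c|x-x'|^2/(t-t')}\lesssim|z-z'|^{-d}\;.
\end{equation}
We write $G$ for the operator with kernel $\Gamma$.

\subsection*{Organisation of the article}

Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:det} defines the enhanced noise, solves the equation and proves continuity of the solution, all deterministically. Section~\ref{sec:stoch} constructs the counterterms and proves the stochastic bounds. The appendices contain the linear theory and the examples. They use only the spaces defined in Section~\ref{sec:setup}.

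\section{Overview of the strategy}\label{sec:overview}

Write the equation as $u=GF(u)$. Let $K_n$ be the part of $G$ below a scale $\mu_n$, and let $G_n=K_{n-1}-K_n$. The effective force at scale $\mu_n$ is the formal solution of $F_n(\phi)=F(\phi+K_nF_n(\phi))$. It satisfies
\begin{equation}\label{e:flow}
F_{m-1}(\phi)=F_m\big(\phi+G_mF_{m-1}(\phi)\big)\;.
\end{equation}
A term of $F_{m-1}-F_m$ containing $k$ noises has range $\mu_m$ and size $\mu_m^{k\alpha-2}$. Suppose that the field $\phi$ and the test function $\eta$ vary on a larger scale $\mu_n$, and let $\fr=\mu_m/\mu_n$. To sum over $m$, we must gain more than $\fr^{2-k\alpha}$ after subtracting a counterterm. For small $\alpha$ this is almost $\fr^2$.

With constant coefficients, the gain comes from Taylor expanding $\phi$ and $\eta$ to first order. With measurable coefficients, even caloric functions are only $\cC^{\theta_0}$. Three observations replace the expansion.

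\emph{Second order accuracy holds on average.} If $\nabla\phi\in L^2$ and $\hH\phi\in L^1$, then the same is true of smooth functions of $\phi$, because
\begin{equation}\label{e:chain}
\hH\big(g(\phi)\big)=g'(\phi)\,\hH\phi-g''(\phi)\,\nabla\phi\cdot a\nabla\phi\;.
\end{equation}
On a typical cube of size $\mu_m$, such a function is within about $\fr^2$ of a caloric function, and its oscillation is of order $\fr$. On the worst cube we only have a small H\"older gain. We build a norm that records both facts at all scales.

\emph{Local counterterms can match all caloric functions.} By the first observation, the mean of a local term matters only to first order around constants, and only in caloric directions. These directions form an infinite-dimensional space. Nevertheless, any linear functional on it that kills constants can be written, to very high accuracy, as $\psi\mapsto\int(c\cdot\nabla\psi+\wt c\cdot a\nabla\psi)$ with smooth $c$ and $\wt c$. This produces \eqref{e:counter}.

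\emph{There are few caloric functions.} For fixed $\phi$ and $\eta$, the fluctuation of a sum of local terms is small by decorrelation. We need this uniformly in $\phi$ and $\eta$. Bounded caloric functions have polylogarithmic metric entropy, so uniformity over them costs almost nothing. A telescoping sum of caloric approximations then extends the bound to general arguments.

These arguments give bounds that are uniform over $\aA$. Every object is then a uniformly convergent series of terms involving finitely many scales, and each such term is continuous under $H$-convergence. No two-scale expansion is needed.

\section{Uniform bounds and convergence of the solution}\label{sec:det}

\subsection{Setting up the fixed point equations}\label{sec:setup}

\paragraph{Fields.}
Let $\gamma=2-\theta/2$. Let $L$ be a large integer depending only on $d,\lambda,\theta$, fixed in Appendix~\ref{sec:spaces}, and let $\mu_n=L^{-n}$ for $n\ge0$. Let $\dD_n$ be the grid of translates of $[0,\mu_n^2)\times[0,\mu_n)^d$, and write $\mu_I=\mu_n$ for $I\in\dD_n$. A \emph{control} on $I$ is a family of numbers $T_J\ge0$, indexed by $I$ and its descendants, such that
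\begin{equation}\label{e:control}
\max_{J'}T_{J'}\le L^{-\theta}\,T_J\;,\qquad\avg_{J'}T_{J'}\le L^{-\gamma}\,T_J\;,
\end{equation}
where $J'$ runs over the children of $J$. For $f\in L^1_{\rm loc}$ define
\[
\|f\|_{\sS(I)}=\inf\Big\{T_I:\ T\text{ is a control on $I$ and } T_J\ge\mu_J^{-d}\!\int_J|f|\text{ for all }J\Big\}\;,\qquad\|f\|_{\sS_n}=\sup_{I\in\dD_n}\|f\|_{\sS(I)}\;.
\]
These norms are monotone in $|f|$, and $J\mapsto\|f\|_{\sS(J)}$ is itself a control. Directly from the definition,
\[
\|f\|_{\sS_n}\le\mu_n^2\|f\|_{L^\infty}\;,\qquad L^\theta\|f\|_{\sS_{n+1}}\le\|f\|_{\sS_n}\le L^2\|f\|_{\sS_{n+1}}\;.
\]
So they all define the same Banach space $\sS$. Let $\bB$ be the Banach space of continuous $\phi$ with $\nabla\phi\in L^2_{\rm loc}$ and
\[
\|\phi\|_{\bB_n}=\|\phi\|_{L^\infty}+\|\hH\phi\|_{\sS_n}<\infty\;.
\]
Define $\bB^*$ in the same way with $\hH^*$. By Lemma~\ref{lem:algebra}, both are algebras on which smooth functions act, uniformly in $n$.

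For $I\in\dD_n$ let $U_I=Q_{R\mu_n}(I)$, where $R$ is a constant that we enlarge when needed. Set
\[
\sn_I(\phi)=\|\one_{U_I}\hH\phi\|_{\sS_n}\;,\qquad e_I(\phi)=\osc_{U_I}\phi+\sn_I(\phi)\;,\qquad e_n(\phi)=\sup_{I\in\dD_n}e_I(\phi)\lesssim\|\phi\|_{\bB_n}\;.
\]
Then $\sn_I$ measures the distance to caloric functions and $e_I$ the distance to constants. Let $m\ge n$, let $J$ run over the cubes of $\dD_m$ inside $I$, and write $\fr=\mu_m/\mu_n$ here and below. Lemma~\ref{lem:algebra} gives
\begin{equation}\label{e:decay}
\max_Je_J(\phi)\lesssim\fr^\theta e_n(\phi)\;,\qquad\avg_Je_J(\phi)^2\lesssim\fr^2e_n(\phi)^2\;,\qquad\avg_J\sn_J(\phi)\lesssim\fr^\gamma e_n(\phi)\;.
\end{equation}

\paragraph{Forces.}
Lemma~\ref{lem:cutoff} provides a constant $A$, cutoff functions in $\bB$ and $\bB^*$, and functions $\pi_{n,w}$ such that
\[
\supp\pi_{n,w}\subset Q_{A\mu_n}(w)\;,\qquad\|\pi_{n,w}\|_{\bB_n^*}\lesssim1\;,\qquad\mu_n^{-d-2}\int\pi_{n,w}\dd w=1\;.
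\]
A \emph{form} is a linear functional $f$ on the compactly supported elements of $\bB^*$ for which the seminorms
\[
|f|_I=\mu_n^{-d}\sup\big\{|\langle f,\eta\rangle|:\ \supp\eta\subset Q_{A\mu_n}(I),\ \|\eta\|_{\bB^*_n}\le1\big\}\;,\qquad I\in\dD_n,
\]
are finite. We set $|f|_n=\sup_{I\in\dD_n}|f|_I$. These norms are equivalent at consecutive levels, and $|f|_n\lesssim\|f\|_{\sS_n}$ for functions. Inserting the partition $\pi_{m,w}$ bounds $|f|_I$ by a multiple of $\fr^{-2}\avg_J|f|_J$, where $J\in\dD_m$ runs over a neighbourhood of $I$ of size comparable to $\mu_n$. In particular,
\begin{equation}\label{e:coarse}
|f|_n\lesssim\fr^{-2}|f|_m\;,\quad\text{and}\quad|f|_n\lesssim|f|_m\ \text{ if $f$ is supported in a time strip of width }\lesssim\mu_m^2\;.
\end{equation}

For a smooth map $F$ from $\bB$ to forms and $I\in\dD_n$, set
\[
|F|_{I,j}=\sup\big\{|\D^iF(\phi)[\psi_1,\dots,\psi_i]|_I:\ i\le j,\ \|\phi\|_{\bB_n}\le j,\ \|\psi_1\|_{\bB_n},\dots,\|\psi_i\|_{\bB_n}\le1\big\}\;.
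\]
Define $\|F\|_{\sS(I),j}$ in the same way. We say that $F$ has \emph{range} $r$ if $\langle F(\phi),\eta\rangle$ depends only on the restriction of $\phi$ to $Q_r(\supp\eta)$. Using cutoffs, such a map can be evaluated on locally defined fields. We say that $F$ \emph{vanishes to order} $j$ if $\D^iF(y)=0$ for all $i<j$ and all constant fields $y\in\R$.

Lemma~\ref{lem:kernels} provides operators $K_n$ and $G_n=K_{n-1}-K_n$ of range $\lesssim\mu_n$ such that
\begin{equation}\label{e:kernels}
\|K_nf\|_{\bB_n}\lesssim\|f\|_{\sS_n}\;,\qquad\|G_nf\|_{\bB_n}+\mu_n^{\theta_0}[G_nf]_{\theta_0}\lesssim|f|_n\;.
\end{equation}
Here $[\,\cdot\,]_{\theta_0}$ is the parabolic H\"older seminorm. The second bound also holds for $G-K_n$ on forms supported in a time strip of width $\lesssim\mu_n^2$.

All these spaces depend on $a$. When $(a_i,q_i)\to(a,q)$, we compare their elements as follows.
\begin{itemize}
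\item For fields, $\phi_i\conv\phi$ means that $\phi_i\to\phi$ locally uniformly and that $\|\hH_i\phi_i\|_{\sS(I)}$ is bounded for every $I$. For test functions we use $\hH_i^*$.
\item For forms, $f_i\conv f$ means that $|f_i|_I$ is bounded for every $I$, and that $\langle f_i,\eta_i\rangle\to\langle f,\eta\rangle$ whenever $\eta_i\conv\eta$ with supports in a fixed compact set.
\item For maps, $F_i\conv F$ means that the maps and all their derivatives converge in this sense when evaluated on convergent arguments.
\end{itemize}

\paragraph{The enhanced noise.}
Fix an integer $k_*\ge12/\theta$. Let $\tT$ be the set of pairs $\tau=(k,l)$ of non-negative integers with $1\le|\tau|:=k+l\le k_*$. The index $k$ counts factors of $g$, and $l$ counts factors of $h$.

For $\delta>0$ define $N$ by $\mu_{N+1}<\delta\le\mu_N$. For $\delta=0$ set $N=\infty$ and $\xi^0=\xi$. Let $\gG_m=G_m$ for $m\le N$, and $\gG_{N+1}=K_N$. Fix an even function $\rho\in\cC_c^\infty(Q_1(0))$ with integral one. Let $\rho_n=\rho_{(\mu_n)}$ for $n\le N$, and let $\rho_n$ be the Dirac mass for $n>N$.

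Suppose we are given a distribution $\xi$ and, for $\tau\in\tT$ and $1\le m\le N+1$, counterterms
\begin{equation}\label{e:Cm}
C_m^\tau(\phi)=b(z,\phi)+c(z,\phi)\cdot\nabla\phi+\wt c(z,\phi)\cdot a\nabla\phi
\end{equation}
with smooth coefficients that are periodic in $x$. We require that $C^\tau_m$ vanishes to order $l+1-k$, and that $C^\tau_m=0$ if $k=0$ or $|\tau|=1$. Define the pointwise forces
\begin{equation}\label{e:V}
V_n^{(1,0)}(\phi)=g(\phi)\,(\rho_n*\rho_n*\xi^\delta)\;,\qquad V_n^{(0,1)}(\phi)=h(\phi)\nabla\phi\cdot q\nabla\phi\;,\qquad V_n^\tau=-\!\!\sum_{m\le n\wedge(N+1)}\!\!C_m^\tau\;,
\end{equation}
the last formula being for $|\tau|\ge2$. The effective forces are defined recursively in $|\tau|$ by
\begin{equation}\label{e:F}
F_n^\tau=V_n^\tau+\sum_{n<m\le N+1}\big(\Lambda_m^\tau-C_m^\tau\big)\;.
\end{equation}
Here $\Lambda_m^\tau=V_m^\tau-V_{m-1}^\tau$ if $|\tau|=1$, while for $|\tau|\ge2$
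\begin{equation}\label{e:Lambda}
\Lambda_m^\tau(\phi)=\sum_{j\ge1}\frac1{j!}\sum_{\tau_0+\dots+\tau_j=\tau}\D^jF_m^{\tau_0}(\phi)\big[\gG_mF_{m-1}^{\tau_1}(\phi),\dots,\gG_mF_{m-1}^{\tau_j}(\phi)\big]\;.
\end{equation}
For $|\tau|=1$, the map $F_n^\tau$ does not depend on $n$. For $|\tau|\ge2$ we have $F_{m-1}^\tau=F_m^\tau+\Lambda_m^\tau$. So \eqref{e:flow} holds order by order, with $\gG_m$ in place of $G_m$. For $n>N$, the sum $\sum_\tau F_n^\tau$ is the nonlinearity of \eqref{e:reg} with $C^\delta=\sum_{\tau,m}C_m^\tau$.

By induction, $F_n^\tau$ and $\Lambda_n^\tau$ have range $\lesssim\mu_n$. They also vanish to order $l+1-k$, since the term displayed in \eqref{e:Lambda} vanishes to order at least
\[
(l_0+1-k_0-j)+\sum_{i=1}^j(l_i+1-k_i)=l+1-k\;.
\]

The next definition uses an exponent $\nu\in(0,\theta/2]$ and constants $c_j$, which are fixed in Theorem~\ref{thm:stoch}.

\begin{defn}\label{d:enh}
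The datum $\Upsilon=(a,q,\delta,\xi,(C_m^\tau))$ is an \emph{enhanced noise of size $M$} if
\begin{equation}\label{e:enh}
\|V_n^\tau\|_{\sS(I),j}+|F_n^\tau|_{I,j}\le c_jM\mu_n^{2k\theta}\;,\qquad|\Lambda_m^\tau-C_m^\tau|_{I,j}\le c_jM\mu_n^{2k\theta}\,\fr^\nu
\end{equation}
for all $\tau\in\tT$, all $j$, all $n\le m$, and all $I\in\dD_n$ that meet $\{|t|\le j\}$.

For enhanced noises with the same $\xi$ and bounded size, we write $\Upsilon_i\to\Upsilon$ if three conditions hold: $(a_i,q_i)\to(a,q)$; either $\delta_i\equiv\delta$ or $\delta_i\to\delta=0$; and the coefficients of each $C_m^\tau$ converge locally uniformly with all their derivatives.
\end{defn}

\paragraph{The initial value problem.}
Fix an initial time $t_0$ and $u_0\in\cC^\theta(\T^d)$. Lemma~\ref{lem:source} gives a source $\fin$ supported in $[t_0-4,t_0]$ such that
\[
(G\fin)(t_0,\cdot)=u_0\;,\qquad\|\fin\|_{\sS_n}\lesssim\mu_n^\theta\|u_0\|_{\cC^\theta}\;.
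\]
Multiply every $V_n^\tau$ and $C_m^\tau$ by $\one_{[t_0,t_0+1]}(t)$, and then add $\fin$ to $V_n^{(1,0)}$. Call the results $\wt V_n^\tau$ and $\wt C_m^\tau$. The recursion \eqref{e:F}--\eqref{e:Lambda} then defines $\wt F_n^\tau$ and $\wt\Lambda_m^\tau$, with the same ranges and orders of vanishing. Convergence of the series is part of Proposition~\ref{prop:ivp}. Set $\wt F_n=\sum_{\tau\in\tT}\wt F_n^\tau$.

We solve the equation on $[t_0,t_0+\mu_{n_0}^2]$ for a large $n_0$. If $n_0>N$, we keep the full nonlinearity $\wt F_n$, $n>n_0$, as it is. We then reset $N=n_0$, and define $\wt F_{n_0}$ from $\wt F_{n_0+1}$ by one step of \eqref{e:Lambda} with the operator $K_{n_0}$. So we may assume $n_0\le N$.

Let $\vartheta(t)$ be a smooth cutoff at scale $\mu_{n_0}^2$ that equals one for $|t-t_0|\le\mu_{n_0}^2$, and let
\[
v=(G-K_{n_0})\big((1-\vartheta)\fin\big)\;.
\]
The unknowns are fields $\psi_n$ and forms $\rR_n$ for $n_0\le n\le N$. Write
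\[
\phi_n=v+\sum_{n_0\le m\le n}\psi_m\;,\qquad f_n=\wt F_n(\phi_n)+\rR_n\;.
\]
The fixed point system is
\begin{equation}\label{e:system}
\begin{split}
\psi_{n_0}&=(G-K_{n_0})(\vartheta f_{n_0})\;,\qquad\psi_{n+1}=G_{n+1}f_n\;,\\
\rR_n&=\sum_{n\le m\le N}\Big(\wt F_{m+1}\big(\phi_m+\gG_{m+1}f_m\big)-\wt F_m(\phi_m)\Big)\;.
\end{split}
\end{equation}
We solve it in the unit ball of the norm
\begin{equation}\label{e:fpnorm}
\sup_n\mu_n^{-3\theta/4}\|\psi_n\|_{\bB_n}+\sup_n\mu_n^{-3}|\rR_n|_n\;.
\end{equation}
In \eqref{e:fpnorm} and in the estimates for this system, forces at levels $n\ge N$ are measured in the stronger norm $\sS_n$. At a fixed point, subtracting consecutive equations for $\rR_n$ shows that all $f_n$ equal a single form $f$. We then set
\begin{equation}\label{e:u}
u=v+\psi_{n_0}+\sum_{n>n_0}G_nf\;.
\end{equation}

\begin{thm}\label{thm:det}
Let $\Upsilon$ be an enhanced noise of size $M$, let $t_0\in[0,M]$ and let $\|u_0\|_{\cC^\theta}\le M$. There is $n_*(M)$ such that the following holds for every $n_0\ge n_*(M)$, with $t_1=t_0+\mu_{n_0}^2$.
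\begin{enumerate}
\item The system \eqref{e:system} has a unique solution in the unit ball of \eqref{e:fpnorm}, and
\[
\|u\|_{L^\infty}+[u]_\theta+\|u(t_1,\cdot)\|_{\cC^{3\theta/2}}\le C(M,n_0)\;.
\]
\item If $\delta>0$, then $u$ is the unique solution of \eqref{e:reg} on $[t_0,t_1]$ with initial value $u_0$.
\item If $\Upsilon_i\to\Upsilon$ and $u_{0,i}\to u_0$ in $\cC^\theta$, all with the same bound $M$, then $u_i\to u$ uniformly on $[t_0,t_1]\times\T^d$.
\end{enumerate}
\end{thm}

\subsection{Some preliminary lemmas}

We often use the following interpolation. Let $j<j'$. Suppose that $|F|_{I,j'}\le X$, and that $|F(\phi)|_I\le sX$ for some $s\le1$ whenever $\|\phi\|_{\bB_n}\le j'$. The Landau--Kolmogorov inequality on line segments and polarisation give
\begin{equation}\label{e:interp}
|F|_{I,j}\lesssim s^{1-j/j'}X\;.
\end{equation}
So a gain proved for the values of $F$ holds for all its derivatives, with an arbitrarily small loss in the exponent.

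\begin{lem}\label{lem:cubic}
Suppose that $\Lambda$ has range $\lesssim\mu_m$, vanishes to order three, and satisfies $|\Lambda|_{J,j}\lesssim_j1$ for all $J\in\dD_m$. Then $|\Lambda|_{I,j}\lesssim_j\fr^{\theta/2}$ for all $n\le m$ and $I\in\dD_n$.
\end{lem}

\begin{proof}
Let $y$ be a value of $\phi$ on $J$. By locality, when computing $|\Lambda(\phi)|_J$ we may replace $\phi$ by $y+\zeta(\phi-y)$ for a cutoff $\zeta\in\bB$. Lemma~\ref{lem:algebra} gives $\|\zeta(\phi-y)\|_{\bB_m}\lesssim e_J(\phi)$. Hence $|\Lambda(\phi)|_J\lesssim e_J(\phi)^3$ by Taylor's formula. By \eqref{e:decay}, $|\Lambda(\phi)|_I\lesssim\fr^{-2}\fr^{2+\theta}$ on bounded subsets of $\bB_n$. All derivatives are $\lesssim\fr^{-2}$ by \eqref{e:coarse}, so \eqref{e:interp} gives the claim.
\end{proof}

In the rest of this section, constants may depend on $M$ but not on $n_0$.

\begin{prop}\label{prop:ivp}
For all $j$, $n\le m$ and $I\in\dD_n$ we have
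\[
|\wt F_n^\tau|_{I,j}\lesssim\mu_n^{k\theta}\;,\qquad|\wt\Lambda_m^\tau-\wt C_m^\tau|_{I,j}\lesssim\mu_n^{k\theta}\,\fr^\nu\;.
\]
For $n\ge N$, the first bound holds in $\sS(I)$.
\end{prop}

\begin{proof}
We argue by induction on $|\tau|$. By \eqref{e:enh} and the bound on $\fin$, the maps $\wt V_m^\tau$ have size $\mu_m^{k\theta}$ in $\sS_m$. So do their increments in $m$, and these include the $\wt C_m^\tau$. By \eqref{e:Lambda} and \eqref{e:kernels}, $\wt\Lambda_m^\tau$ has size $\mu_m^{k\theta}$ at level $m$, and for $m=N+1$ this holds in $\sS_m$. This settles the levels $n\ge N$, also when $N$ has been reset. By \eqref{e:F}, it remains to prove the second bound. For $k=0$ it follows from Lemma~\ref{lem:cubic}.

Let $k\ge1$, and write $Y=\Lambda_m^\tau-C_m^\tau$ and $\wt Y=\wt\Lambda_m^\tau-\wt C_m^\tau$. All operators involved have range $\lesssim\mu_m$. So there is a constant $R$ such that $\wt Y=Y$ at times in $[t_0+R\mu_m^2,\,t_0+1-R\mu_m^2]$. Moreover $\wt Y=0$ at times outside $[t_0-R\mu_m^2,\,t_0+1+R\mu_m^2]$. Indeed, there the forces of lower order do not depend on $\phi$, and every term of \eqref{e:Lambda} contains a derivative.

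For each $n'$, choose a smooth function $\vartheta_{n'}(t)$ with $|\vartheta_{n'}'|\lesssim\mu_{n'}^{-2}$ that is supported in $[t_0+R\mu_{n'}^2,\,t_0+1-R\mu_{n'}^2]$ and equals one on $[t_0+2R\mu_{n'}^2,\,t_0+1-2R\mu_{n'}^2]$. Then
\[
\wt Y=(1-\vartheta_m)\wt Y+\vartheta_nY+\sum_{n<n'\le m}(\vartheta_{n'}-\vartheta_{n'-1})Y\;.
\]
The first term is supported in two strips of width $\lesssim\mu_m^2$. The factor $\vartheta_{n'}-\vartheta_{n'-1}$ is bounded in $\bB^*_{n'}$ and supported in two strips of width $\lesssim\mu_{n'}^2$. By \eqref{e:coarse} and \eqref{e:enh},
\[
|\wt Y|_{I,j}\lesssim\mu_m^{k\theta}+\sum_{n\le n'\le m}\mu_{n'}^{2k\theta}\Big(\frac{\mu_m}{\mu_{n'}}\Big)^\nu\lesssim\mu_n^{k\theta}\,\fr^\nu\;.\qedhere
\]
\end{proof}

Truncating the expansion at order $k_*$ produces the error
\[
\eE_n(\phi)=\wt F_{n+1}\big(\phi+\gG_{n+1}\wt F_n(\phi)\big)-\wt F_n(\phi)\;,\qquad n\le N.
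\]

\begin{lem}\label{lem:trunc}
If $\|\phi\|_{\bB_n}\lesssim1$ and $e_n(\phi)\lesssim\mu_n^{3\theta/4}$, then in the norms of level $n$
\[
|\wt F_n(\phi)|\lesssim\mu_n^\theta\;,\quad|\D\wt F_n(\phi)|\lesssim\mu_n^{3\theta/4}\;,\quad|\D^2\wt F_n(\phi)|\lesssim1\;,\quad|\eE_n(\phi)|+|\D\eE_n(\phi)|\lesssim\mu_n^4\;.
\]
\end{lem}

\begin{proof}
Consider a map of range $\lesssim\mu_n$ and size $\mu_n^{k\theta}$ that vanishes to order $l+1-k$. As in Lemma~\ref{lem:cubic}, its $i$-th derivative at $\phi$ is
\begin{equation}\label{e:vanish}
\lesssim\mu_n^{k\theta}\,e_n(\phi)^{(l+1-k-i)_+}\;.
\end{equation}
This gives the first three bounds.

For the last, expand $\wt F_{n+1}$ around $\phi$ to order $k_*$. The increment is $\lesssim\mu_n^\theta$ and has bounded derivative, so the Taylor remainder and its derivative are $\lesssim\mu_n^{k_*\theta}$. In the Taylor polynomial, the terms of total index $|\tau|\le k_*$ add up to $\wt F_n(\phi)$ by \eqref{e:Lambda}. Each of the finitely many other terms satisfies \eqref{e:vanish} with $k+l>k_*$. For $i\le1$ this is $\lesssim\mu_n^{\frac34\theta\max(k,l)}\le\mu_n^4$.
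\end{proof}

\begin{lem}\label{lem:cont}
If $\Upsilon_i\to\Upsilon$, then $\Lambda_m^\tau$ and $F_n^\tau$ converge in the sense of $\conv$. For $\Lambda_m^\tau$, this uses the hypotheses only at indices of order less than $|\tau|$. If also $u_{0,i}\to u_0$ in $\cC^\theta$, then $\wt\Lambda_m^\tau$ and $\wt F_n^\tau$ converge.
\end{lem}

\begin{proof}
Every derivative of a map in \eqref{e:V} is a sum of products. In each product, one factor converges locally uniformly. The other is $1$, a gradient, a flux, or of the form $\nabla\phi\cdot q\nabla\psi$, and it converges vaguely by Lemma~\ref{lem:Hconv}. So $V_n^\tau$ and $C_m^\tau$ converge.

A bounded subset of $\sS$ gives mass $\lesssim r^\theta$ to a bounded piece of a time strip of width $r^2$. So the factor $\one_{[t_0,t_0+1]}$ does not affect this convergence. By Lemma~\ref{lem:Hconv}, the sources $\fin$ converge and the operators $\gG_m$ preserve convergence. Hence so does the recursion \eqref{e:Lambda}. Finally, the tails of the series \eqref{e:F} are uniformly small, by \eqref{e:enh} and Proposition~\ref{prop:ivp}.
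\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}

\emph{Existence.} Write $v=G\fin-G(\vartheta\fin)-K_{n_0}((1-\vartheta)\fin)$. The first term is bounded in $\bB_0$, and the other two are $\lesssim\mu_{n_0}^\theta$ in $\bB_{n_0}$. By \eqref{e:decay}, every element of the unit ball of \eqref{e:fpnorm} satisfies
\[
\|\phi_n\|_{\bB_n}\lesssim1\;,\qquad e_n(\phi_n)\lesssim\mu_n^\theta+\sum_{m\le n}\Big(\frac{\mu_n}{\mu_m}\Big)^\theta\mu_m^{3\theta/4}\lesssim\mu_n^{3\theta/4}\;.
\]
So Lemma~\ref{lem:trunc} applies to $\phi_n$ and along all segments used below. It gives $|f_n|_n\lesssim\mu_n^\theta$. Hence the right-hand side of the equation for $\psi_n$ is $\lesssim\mu_n^\theta$ in $\bB_n$.

The $m$-th summand in the equation for $\rR_n$ equals
\begin{equation}\label{e:summand}
\eE_m(\phi_m)+\int_0^1\D\wt F_{m+1}\Big(\phi_m+\gG_{m+1}\big(\wt F_m(\phi_m)+s\rR_m\big)\Big)\big[\gG_{m+1}\rR_m\big]\dd s\;.
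\end{equation}
At level $m$ this is $\lesssim\mu_m^{3+3\theta/4}$. By \eqref{e:coarse}, the sum over $m\ge n$ is $\lesssim\mu_n^{3+3\theta/4}$ at level $n$. Thus the image of the unit ball has norm $\lesssim\mu_{n_0}^{\theta/4}$.

Now take two elements of the ball at distance $r$. Their fields $\phi_n$ differ by $\lesssim r\mu_{n_0}^{3\theta/4}$ in $\bB_n$. So their forms $f_n$ differ by $\lesssim r\mu_{n_0}^{3\theta/4}\mu_n^{3\theta/4}$, and the expressions \eqref{e:summand} differ by $\lesssim r\mu_{n_0}^{3\theta/4}\mu_m^3$. The map therefore has Lipschitz constant $\lesssim\mu_{n_0}^{3\theta/4}$. For large $n_0$ it is a contraction of the unit ball. The fixed point is periodic in $x$ by uniqueness.

\emph{Regularity.} If $\delta>0$, then $f\in\sS$ and $u=\phi_N+K_Nf$. The equation for $\rR_N$ says that $f=\wt F_{N+1}(u)$. So for every $\delta$ and every $n\ge n_0$ we have
\[
f=\wt F_n(\phi_n)+\rR_n\;,\qquad e_n(\phi_n)\lesssim\mu_n^{3\theta/4}\;,
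\]
where we put $\phi_n=u$ and $\rR_n=0$ for $n>N$. In particular $|f|_n\lesssim\mu_n^\theta$ for all $n\ge n_0$. By Lemma~\ref{lem:kernels}, $v+\psi_{n_0}$ is $\theta_0$-H\"older with a constant depending on $n_0$. Summing \eqref{e:u} with the help of \eqref{e:kernels} bounds $[u]_\theta$.

For large $n$, we have $\wt F_n^\tau=F_n^\tau$ near the time $t_1$. There, the terms with $k\ge1$ are $\lesssim\mu_n^{2\theta}$ by \eqref{e:enh}, and those with $k=0$ are $\lesssim\mu_n^{3\theta/2}$ by \eqref{e:vanish}. Since $G_n$ has range $\lesssim\mu_n$ and $3\theta/2<\theta_0$, the same summation bounds $u(t_1,\cdot)$ in $\cC^{3\theta/2}$.

\emph{The equation for $\delta>0$.} The identity $f=\wt F_{N+1}(u)$ says that $f-\fin$ is the nonlinearity of \eqref{e:reg} restricted to $[t_0,t_0+1]$. Also
\[
u=Gf-(G-K_{n_0})\big((1-\vartheta)(f-\fin)\big)\;,
\]
and the last term vanishes for $t\le t_1$ by causality. So $u$ solves \eqref{e:reg} on $[t_0,t_1]$ with initial value $u_0$.

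For uniqueness, let $u$ and $u'$ be solutions on $[t_0,t_0+T]$ with the same initial value and H\"older exponent $\theta'\le1$. All integrals below are restricted to this time interval. Test the equation against $u-u(z)$ times the square of a smooth cutoff. The quadratic term is absorbed on small cylinders, and we get $r^{-d}\int_{Q_r(z)}|\nabla u|^2\lesssim r^{2\theta'}$. The same holds for $u'$. Let
\[
X=\|u-u'\|_{L^\infty}+\sup_{z,\ r\le\sqrt T}\Big(r^{-d}\int_{Q_r(z)}|\nabla(u-u')|^2\Big)^{\frac12}<\infty\;.
\]
By Cauchy--Schwarz, $r^{-d}\int_{Q_r(z)}|\hH(u-u')|\lesssim r^{\theta'}X$ for $r\le\sqrt T$. Then \eqref{e:Aronson} gives $\|u-u'\|_{L^\infty}\lesssim T^{\theta'/2}X$, and the Caccioppoli inequality gives $X\lesssim T^{\theta'/2}X$. So $X=0$ for small $T$, and we iterate.

\emph{Continuity.} Start the Picard iteration for \eqref{e:system} from zero. Each component of an iterate is obtained from the previous iterate by the maps $\wt F_n$, the linear operators, and a series with uniformly small tails. By Lemmas~\ref{lem:cont} and~\ref{lem:Hconv}, it converges in the sense of $\conv$ as $i\to\infty$. The contraction is uniform in $i$, so each $\psi_n$ at the fixed point converges locally uniformly. The same holds for $v$, and for $K_Nf$ when $\delta_i\equiv\delta>0$. The tails of \eqref{e:u} are uniformly small, so $u_i\to u$. \qed

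\section{Construction and convergence of the stochastic terms}\label{sec:stoch}

\begin{thm}\label{thm:stoch}
One can choose $\nu$, the constants $c_j$, and deterministic counterterms $C_m^\tau$ for every $(a,q)\in\aA$ and $\delta\in[0,1]$, so that the following holds.
\begin{enumerate}
\item Almost surely, $\Upsilon$ is an enhanced noise of size $M$, where $\E M\le1$. For $\delta=0$ it does not depend on $\varrho$.
\item For $\delta>0$, the sum $\sum_{\tau,m}C_m^\tau$ has the form \eqref{e:counter} and is covariant under translations.
\item Let $(a_i,q_i)\to(a,q)$, and let either $\delta_i\equiv\delta$ or $\delta_i\to\delta=0$. Then the coefficients of each $C_m^\tau$ converge locally uniformly with all their derivatives.
\end{enumerate}
\end{thm}

We write $X=\oO(x)$ if $|X|$ is bounded by a random variable whose $L^p$ norm is $\lesssim_p x$ for every $p<\infty$.

A \emph{local functional at scale $m$ of size $x$} is a random family $\Lambda_w(\phi;\eta)$ that is continuous in $w\in\R^{1+d}$, smooth in $\phi\in\bB$ and linear in $\eta\in\bB^*$, and has the following properties for some constants $R$ and $k$.
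\begin{itemize}
\item $\Lambda_w(\phi;\eta)$ depends only on the restrictions of $\phi$, $\eta$ and $\xi$ to $Q_{R\mu_m}(w)$.
\item For deterministic $\phi$ and $\eta$, it lies in the Wiener chaoses of order at most $k$.
\item For every $j$ and $J\in\dD_m$, the supremum over $w\in J$ of the $\cC^j$ norm of $\Lambda_w$ on the ball of radius $j$ in $\bB_m\times\bB_m^*$ is $\oO(x)$.
\end{itemize}
Using cutoffs and enlarging $R$, we can evaluate $\Lambda_w$ on any bounded caloric $\phi$ and bounded adjoint caloric $\eta$ on $Q_{R\mu_m}(w)$. The same bounds then hold in terms of their supremum norms. The associated map is
\[
\langle\Lambda(\phi),\eta\rangle=\mu_m^{-2}\int\Lambda_w(\phi;\eta)\dd w\;.
\]
The following proposition is the core of the article.

\begin{prop}\label{prop:loc}
Let $\kappa>0$ and $\sigma>\theta/2$ with $\sigma\notin\{1,2\}$. Let $\Lambda$ be a local functional at scale $m$ of size $\mu_m^{\sigma+\kappa}$. Assume that one of the following holds:
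\begin{enumerate}
\item[(a)] $\sigma>2-\beta/2$;
\item[(b)] $\sigma>1-\beta/2$, and $\Lambda_w(y;1)=0$ for all $w$ and all constants $y$.
\end{enumerate}
Then there are $\nu=\nu(\sigma,\beta,\theta)>0$ and a deterministic $C$ of the form \eqref{e:Cm} such that
\begin{equation}\label{e:loc}
|\Lambda-C|_{I,j}=\oO(\mu_n^\sigma\,\fr^\nu)\qquad\text{for all $j$, $n\le m$ and $I\in\dD_n$}\;.
\end{equation}
For every $j$, uniformly in $z$ and locally uniformly in $y$, the coefficients of $C$ satisfy
\begin{equation}\label{e:coef}
|\d_y^jb(z,y)|\lesssim\one_{\sigma<2}\,\mu_m^{\sigma-2}\;,\qquad|\d_y^jc(z,y)|+|\d_y^j\wt c(z,y)|\lesssim\one_{\sigma<1}\,\mu_m^{\sigma-1}\;.
\end{equation}
\end{prop}

We will construct $C$ from a deterministic local functional $C_w$ of size $\mu_m^\sigma$. If $\eta$ is supported near $I\in\dD_n$, only points $w$ in a bounded number of cubes $I'\in\dD_n$ contribute. Therefore
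\begin{equation}\label{e:reduce}
\mu_n^{-d}\,|\langle(\Lambda-C)(\phi),\eta\rangle|\lesssim\fr^{-2}\sum_{I'}\Big|\frac1{|I'|}\int_{I'}(W_w+Z_w)(\phi;\eta)\dd w\Big|\;,
\end{equation}
where
\[
\bar\Lambda_w=\E\Lambda_w\;,\qquad W_w=\bar\Lambda_w-C_w\;,\qquad Z_w=\Lambda_w-\bar\Lambda_w\;.
\]
The same inequality for derivatives gives the crude bound $|\Lambda-C|_{I,j}=\oO(\mu_m^\sigma\fr^{-2})$. If $\sigma>2$, this proves the proposition with $C=0$. Otherwise, by \eqref{e:interp}, it suffices to show that the averages in \eqref{e:reduce} are $\oO(\mu_m^\sigma\fr^{\varsigma})$ for some $\varsigma>2-\sigma$, uniformly on bounded subsets of $\bB_n\times\bB_n^*$. We do this separately for $W$ and $Z$.

\subsection{The counterterm and the expectation}\label{sec:mean}

To define $C_w$, translate $w$ to the origin and rescale $\mu_m$ to one. In these variables we take
\[
C_w(\phi;\eta)=\int\eta\,\Big(b_w(z,\phi)+c_w(z,\phi)\cdot\nabla\phi+\wt c_w(z,\phi)\cdot a\nabla\phi\Big)\dd z\;.
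\]
The coefficients will be smooth, supported in a fixed ball, and $\lesssim\mu_m^\sigma$ together with their $y$-derivatives. Undoing the scaling and integrating over $w$ then gives \eqref{e:coef}.

Below, $J\in\dD_m$ is the cube containing $w$. For any cube we abbreviate $e_J=e_J(\phi)+e_J(\eta)$ and $\sn_J=\sn_J(\phi)+\sn_J(\eta)$, with $\hH^*$ used for $\eta$. For a cube $J$ of any level $n'$, we also use the caloric replacements
\begin{equation}\label{e:replace}
\phi_J=\phi-G(\one_{U_J}\hH\phi)\;,\qquad\eta_J=\eta-G^*(\one_{U_J}\hH^*\eta)\;.
\end{equation}
They are caloric and adjoint caloric on $U_J$, respectively. By Lemma~\ref{lem:potential}, they differ from $\phi$ and $\eta$ by $\lesssim\sn_J$ in the norms of level $n'$.

\paragraph{The case $1<\sigma<2$.} Take $b_w(z,y)=\bar\Lambda_w(y;1)\rho(z)$ and $c_w=\wt c_w=0$. Then $W_w(y;1)=0$ for all $y$, so $|W_w(\phi;\eta)|\lesssim\mu_m^\sigma e_J$. By \eqref{e:decay}, the average is $\lesssim\mu_m^\sigma\fr$. This suffices because $1>2-\sigma$.

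\paragraph{The case $\sigma<1$.} Apply Lemma~\ref{lem:reproduce} with $s=\mu_m^{\kappa/(d+2)}$, and with $j$ so large that $s^{j\theta_0}\le\mu_m^2$. This $j$ does not depend on $m$. We obtain operators $\pP$ and $\pP^*$ that reproduce caloric and adjoint caloric functions up to a relative error $\lesssim\mu_m^2$. Their kernels $p$ and $p^*$ are $\lesssim\mu_m^{-\kappa}$. Define
\begin{equation}\label{e:bdef}
b_w(z,y)=\bar\Lambda_w\big(y;p^*(\cdot,z)\big)\;,\qquad b'_w(z,y)=\D\bar\Lambda_w(y;1)\big[p(\cdot,z)\big]-\d_yb_w(z,y)\;.
\end{equation}
Since $\pP1=\pP^*1=1$, we have $\int b'_w(z,y)\dd z=0$. So Lemma~\ref{lem:gradient} gives $c_w$ and $\wt c_w$ such that
\[
\int b'_w\,\psi=\int\big(c_w\cdot\nabla\psi+\wt c_w\cdot a\nabla\psi\big)\qquad\text{for caloric }\psi\;.
\]
All these coefficients are $\lesssim\mu_m^{\sigma+\kappa}\mu_m^{-\kappa}$, as required. For caloric $\psi$ and adjoint caloric $\eta$, the construction gives
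\begin{equation}\label{e:match}
W_w(y;\eta)=\bar\Lambda_w(y;\eta-\pP^*\eta)\;,\qquad\D W_w(y;1)[\psi]=\D\bar\Lambda_w(y;1)[\psi-\pP\psi]\;.
\end{equation}
Both expressions are $\lesssim\mu_m^{\sigma+2}$ for bounded arguments.

Now take general $\phi$ and $\eta$, and enlarge $U_J$ so that it contains the supports used above. Let $y=\phi_J(w)$. The oscillations of $\phi_J$ and $\eta_J$ on $U_J$ are $\lesssim e_J$. Taylor's formula gives
\[
\Big|W_w(\phi;\eta)-W_w(y;\eta_J)-\eta_J(w)\,\D W_w(y;1)[\phi_J-y]\Big|\lesssim\mu_m^\sigma\big(\sn_J+e_J^2\big)\;.
\]
Hence $|W_w(\phi;\eta)|\lesssim\mu_m^\sigma(\mu_m^2+\sn_J+e_J^2)$. By \eqref{e:decay} and $\mu_m\le\fr$, the average is $\lesssim\mu_m^\sigma\fr^\gamma$. This suffices because $\gamma=2-\theta/2>2-\sigma$.

\medskip
In both cases, $C$ inherits the order of vanishing of $\Lambda_w$. If $\Lambda_w(y;\cdot)=0$ for all $y$, then $b_w=0$, so $C$ vanishes on constants. If also $\D\Lambda_w(y;\cdot)=0$, then $C=0$.

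\subsection{The fluctuation}

Let $\beta'=\beta/2$ in case (a) and $\beta'=\beta/2+1$ in case (b), so that $\beta'>2-\sigma$. For $n'\le m$ and $J\in\dD_{n'}$, set
\[
Z_J=\frac1{|J|}\int_JZ_w\dd w\;.
\]
For $r\ge1$, let $\mathbb H_J(r)$ be the set of pairs $(\phi,\eta)$ that are caloric and adjoint caloric on $U_J$, respectively, and bounded there by $r$. We equip it with the supremum norm.

\begin{lem}\label{lem:fluct}
For every $r\geq 1$ and $\varsigma<\beta'$, the supremum and the Lipschitz constant of $Z_J$ on $\mathbb H_J(r)$ are bounded by a random variable $Y_J=\oO\big(\mu_m^\sigma(\mu_m/\mu_{n'})^\varsigma\big)$.
\end{lem}

\begin{proof}
Write $s=\mu_m/\mu_{n'}$. For a fixed pair $(\phi,\eta)$, the Schur test and \eqref{e:noise} give
\[
\E Z_J^2\le\frac1{|J|^2}\iint_{J\times J}\mathrm{cor}_{R\mu_m}(w,w')\,\|Z_w\|_{L^2}\|Z_{w'}\|_{L^2}\dd w\dd w'\lesssim\frac{s^\beta}{|J|}\int_J\|Z_w\|_{L^2}^2\dd w\;.
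\]
We always have $\|Z_w\|_{L^2}\lesssim\mu_m^\sigma$. In case (b) we have $\|Z_w\|_{L^2}\lesssim\mu_m^\sigma e_{J'}$ for $w\in J'\in\dD_m$. Applying \eqref{e:decay} to cutoffs of $\phi$ and $\eta$ then gains another factor $s^2$. In both cases $\|Z_J(\phi;\eta)\|_{L^2}\lesssim\mu_m^\sigma s^{\beta'}$.

If $U_J$ is large enough, then $Z_J$ depends only on the restrictions of its arguments to a concentric box that is smaller by a fixed factor. In the supremum norm on that box, each derivative of $Z_J$ is $\oO(\mu_m^\sigma)$, uniformly on $\mathbb H_J(r)$. By Lemma~\ref{lem:entropy}, $\mathbb H_J(r)$ has a deterministic $s^{\beta'}$-net for this norm, whose cardinality $\mathcal N$ satisfies $\log\mathcal N\lesssim(1+|\log s|)^{d+3}$.

Hypercontractivity \cite{Janson} states that $\|X\|_{L^p}\le(p-1)^{k/2}\|X\|_{L^2}$ for $p\ge2$ in the chaoses of order at most $k$. We use it with the exponent $p+\log\mathcal N$. It shows that the maximum of $|Z_J|$ over the net has $L^p$ norm
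\[
\lesssim(p+\log\mathcal N)^{k/2}\,\mu_m^\sigma\,s^{\beta'}\;.
\]
The error made in passing to the net is $\oO(\mu_m^\sigma s^{\beta'})$. This proves the bound on the supremum. The bound on the Lipschitz constant follows by interpolation on $\mathbb H_J(r+1)$, as in \eqref{e:interp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
It remains to bound $Z_{I'}(\phi;\eta)$ for $I'\in\dD_n$ and $(\phi,\eta)$ in a bounded subset of $\bB_n\times\bB_n^*$. All the replacements \eqref{e:replace} lie in $\mathbb H_J(r)$ for a fixed $r$. Write $\hat J$ for the parent of $J$, and note that $U_J\subset U_{\hat J}$. Since $Z_{\hat J}$ is the mean of $Z_J$ over the children of $\hat J$, we have the telescoping identity
\begin{align*}
Z_{I'}(\phi;\eta)&=Z_{I'}(\phi_{I'};\eta_{I'})+\sum_{n<n'\le m}\ \avg_{J\in\dD_{n'}}\Big(Z_J(\phi_J;\eta_J)-Z_J(\phi_{\hat J};\eta_{\hat J})\Big)\\
&\qquad+\avg_{J\in\dD_m}\Big(Z_J(\phi;\eta)-Z_J(\phi_J;\eta_J)\Big)\;,
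\end{align*}
where all cubes lie in $I'$. By \eqref{e:decay}, the term with index $n'$ is bounded by a multiple of
\[
\max_JY_J\cdot\avg_J\big(\sn_J+\sn_{\hat J}\big)\lesssim\Big(\frac{\mu_{n'}}{\mu_n}\Big)^\gamma\max_JY_J\;.
\]
This bound no longer depends on $(\phi,\eta)$. The maximum is over $(\mu_n/\mu_{n'})^{d+2}$ cubes. Since all moments are available, it costs an arbitrarily small power of $\mu_n/\mu_{n'}$. The last term is treated in the same way, using the Lipschitz bound in the definition of a local functional. The first term is bounded by $Y_{I'}$.

Summing over $n'$, we find that the supremum of $|Z_{I'}|$ is $\oO(\mu_m^\sigma\fr^\varsigma)$ for every $\varsigma<\min(\gamma,\beta')$. Since $\min(\gamma,\beta')>2-\sigma$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stoch}}

For $\tau=(k,l)\in\tT$ set
\[
\sigma_\tau=k\alpha-(2|\tau|-1)\kappa\;.
\]
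Our assumptions give $\alpha>2\theta$, $2\alpha>2-\beta/2$ and $\alpha>1-\beta/2$. So we can fix $\kappa>0$ small enough that the following hold for all $\tau\in\tT$ with $k\ge1$:
\begin{itemize}
\item $\sigma_\tau>2k\theta$ and $\sigma_\tau>1-\beta/2$, and also $\sigma_\tau>2-\beta/2$ if $k\ge2$;
\item for $i=1,2$, we have $\sigma_\tau>i$ whenever $k\alpha>i$. In particular $\sigma_\tau\notin\{1,2\}$.
\end{itemize}

\emph{Bounds for $\delta>0$.} We construct the counterterms by induction on $|\tau|$, and prove that for $I\in\dD_n$
\begin{equation}\label{e:annealed}
\|V_n^\tau\|_{\sS(I),j}+|F_n^\tau|_{I,j}=\oO(\mu_n^{\sigma_\tau})\;,\qquad|\Lambda_m^\tau-C_m^\tau|_{I,j}=\oO(\mu_n^{\sigma_\tau}\fr^\nu)\;.
\end{equation}
For $n\ge N$ we bound $F_n^\tau$ in $\sS(I)$. If $k=0$, the objects are deterministic, and Lemma~\ref{lem:cubic} gives \eqref{e:annealed} with $1$ in place of $\mu_n^{\sigma_\tau}\ge1$.

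For $\tau=(1,0)$, the first bound in \eqref{e:noise} and Sobolev embedding show that $\rho_n*\xi^\delta$ is $\oO(\mu_n^{\alpha-2})$, uniformly on each cube of $\dD_n$. This bounds $V_n^\tau$. The map $\Lambda_m^\tau$ is associated with
\[
\Lambda_w(\phi;\eta)=\mu_m^2\,\big((\rho_m+\rho_{m-1})*\xi^\delta\big)(w)\;\big((\rho_m-\rho_{m-1})*(g(\phi)\eta)\big)(w)\;.
\]
This is a local functional of size $\mu_m^\alpha=\mu_m^{\sigma_\tau+\kappa}$. It satisfies (b) and has mean zero. So Proposition~\ref{prop:loc} applies and gives $C=0$.

Let $|\tau|\ge2$ and $k\ge1$. In every term of \eqref{e:Lambda} we have $\sum_i\sigma_{\tau_i}\ge\sigma_\tau+\kappa$. By the induction hypothesis, the local form of \eqref{e:kernels} and H\"older's inequality,
\[
\Lambda_w(\phi;\eta)=\mu_m^{-d}\,\langle\Lambda_m^\tau(\phi),\pi_{m,w}\eta\rangle
\]
has size $\mu_m^{\sigma_\tau+\kappa}$. It is a polynomial of degree at most $k$ in $\xi^\delta$, built from operators of range $\lesssim\mu_m$. Since $\delta\lesssim\mu_m$, it is a local functional. If $k\ge2$, then (a) holds. If $k=1$, then $l\ge1$, so $\Lambda_m^\tau$ vanishes on constants and (b) holds. We let $C_m^\tau$ be the counterterm of Proposition~\ref{prop:loc}. This gives the second bound in \eqref{e:annealed}.

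The inequality $|\nabla\phi|\le\mu_n^{-1}+\mu_n|\nabla\phi|^2$ shows that $\|\nabla\phi\|_{\sS_n}\lesssim\mu_n$ on bounded subsets of $\bB_n$. So \eqref{e:coef} gives
\[
\|V_n^\tau\|_{\sS(I),j}\lesssim\sum_{m\le n}\Big(\one_{\sigma_\tau<2}\,\mu_m^{\sigma_\tau-2}\mu_n^2+\one_{\sigma_\tau<1}\,\mu_m^{\sigma_\tau-1}\mu_n\Big)\lesssim\mu_n^{\sigma_\tau}\;.
\]
Summing \eqref{e:F} bounds $F_n^\tau$. At level $N$, the bound in $\sS(I)$ follows from $F_N^\tau=V_{N+1}^\tau+\Lambda_{N+1}^\tau$. This closes the induction.

For $k\ge1$ we have $\sigma_\tau>2k\theta$. Up to periodicity, a bounded time window meets $\lesssim\mu_n^{-d-2}$ cubes of $\dD_n$. Decrease $\nu$, and sum high moments of \eqref{e:annealed} over $I$, $n$ and $m$. For each $j$, this gives \eqref{e:enh} with a random variable $M^{(j)}$ in place of $c_jM$, where $\E M^{(j)}$ is bounded uniformly in $(a,q,\delta)$. Choose $c_j\ge2^j\sup\E M^{(j)}$ and set $M=\sum_{j\ge1}M^{(j)}/c_j$.

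\emph{Form of the counterterm.} For $\delta>0$ and $|\tau|\ge2$, unfolding the recursion writes $\Lambda_m^\tau$ as a finite sum of compositions. Each consists of at most $|\tau|$ pointwise forces of lower order, differentiated a bounded number of times and joined by linear operators. At a constant field $y$, the values at $y$ of $g$, $h$ and their derivatives factor out. The construction of Section~\ref{sec:mean} is linear in $\bar\Lambda_w(y;\cdot)$ and $\D\bar\Lambda_w(y;\cdot)$. So \eqref{e:counter} follows by induction.

The grids $\dD_n$ enter only the norms. The cutoffs, the operators and the law of $\xi$ are all covariant under translations. Hence so are the counterterms, and in particular they are periodic in $x$.

\emph{The case $\delta=0$.} Fix $(a,q)$, take $\delta_i=1/i$, and set $M=\liminf_iM_i$. Then $\E M\le1$ by Fatou's lemma. We again argue by induction on $|\tau|$. Assume that at lower orders the counterterms for $\delta=0$ have been defined, that they are the limits of those for $\delta_i$, and that \eqref{e:enh} holds. Then $\Lambda_m^\tau$ is defined for $\delta=0$.

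By Lemma~\ref{lem:cont}, for every realisation with $M<\infty$, the maps $\Lambda_m^\tau$ converge along every subsequence on which $M_i$ is bounded. Now evaluate $\Lambda_w$ and its derivatives on convergent deterministic arguments. The limits are measurable, since we may use the subsequence on which $M_i\le M+1$. As $\P(M_i>R)\le1/R$, the convergence holds in probability. The second moments are uniformly bounded, so the expectations converge.

Define $C_m^\tau$ for $\delta=0$ by the formulas of Section~\ref{sec:mean}. No mollifier $\varrho$ enters this definition. By \eqref{e:bdef} and dominated convergence, the coefficients converge pointwise. For fixed $m$, all their derivatives are locally bounded uniformly in $i$. So they converge locally uniformly with all derivatives. The bounds \eqref{e:enh} on $V_n^\tau$ and $\Lambda_m^\tau-C_m^\tau$ now pass to the limit along a subsequence with $M_i\to M$. Hence the series \eqref{e:F} converges for $\delta=0$, and the bound on $F_n^\tau$ passes to the limit too. This closes the induction.

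\emph{Continuity.} For a general sequence $(a_i,q_i,\delta_i)$, all the enhanced noises are now defined. The moment bounds on $\Lambda_w$ hold for $\delta=0$ as well, by Fatou's lemma. The functions $\pi_{m,w}$, $p(\cdot,z)$ and $p^*(\cdot,z)$ converge by Lemma~\ref{lem:Hconv}. So the same induction shows that the expectations defining the counterterms converge. This proves the third claim. \qed

\begin{rmk}\label{rmk:BPHZ}
Let $a$ and $q$ be constant and $\delta>0$. Iterating \eqref{e:flow} shows that the $F_0^\tau$ are the coefficients of the formal solution of $F_0(\phi)=F(\phi+K_0F_0(\phi))$. Here $F$ is the renormalised nonlinearity and $K_0$ is a smoothly truncated heat kernel. For $|\tau|\ge2$ our counterterms satisfy
\[
\E F_0^\tau(y)=0\quad\text{if }k\alpha\le2\;,\qquad\E\,\D F_0^\tau(y)[x_i]=0\quad\text{if }k\alpha\le1\;,
\]
and these conditions determine them recursively.

To see this, note that $\pP$ and $\pP^*$ now fix affine functions of $x$, because $\rho$ is even. So \eqref{e:match} vanishes on such functions. By translation invariance, $\int W_w(y;\eta)\dd w=W_0(y;1)\int\eta=0$. Similarly,
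\[
\int\D W_w(y;\eta)[x_i]\dd w=\D W_0(y;1)[x_i]\int\eta+\d_yW_0\Big(y;\int w_i\,\eta(\cdot+w)\dd w\Big)=0\;,
\]
since the last argument is affine in $x$. For the gPAM with white noise on $\T^2$ we have $\alpha=1$, and the counterterm is $\E[\xi^\delta K_0\xi^\delta]\,g'(u)g(u)$, as in \cite{Hai14}.
\end{rmk}

\appendix

\section{Bounds in the function spaces}\label{sec:spaces}

All statements in the first three appendices have adjoint versions with the same proofs.

\begin{lem}\label{lem:potential}
Let $I\in\dD_n$, $f\in\sS$ and $v=G(\one_If)$. Then $v$ is continuous, $\hH v=\one_If$, and
\[
\|v\|_{L^\infty}+\Big(\mu_n^{-d}\int|\nabla v|^2\Big)^{\frac12}\lesssim\|f\|_{\sS(I)}\;.
\]
\end{lem}

\begin{proof}
The first condition in \eqref{e:control} gives $r^{-d}\int_{Q_r(z)\cap I}|f|\lesssim(r/\mu_n)^\theta\|f\|_{\sS(I)}$ for $r\le\mu_n$. Summing \eqref{e:Aronson} over dyadic annuli bounds $G(\one_I|f|)$. It also shows that small neighbourhoods of the diagonal contribute uniformly little, so $v$ is continuous. For bounded $f$, the energy identity gives $\lambda\int|\nabla v|^2\le\int_I|f||v|$. The general case follows by truncating $f$.
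\end{proof}

\begin{lem}\label{lem:algebra}
If $L$ is large enough, then \eqref{e:decay} holds. Moreover, let $E$ be a measurable set and $U=Q_{\mu_n/R}(E)$ with $R\ge1$. Every continuous $\phi$ on $U$ with $\nabla\phi\in L^2_{\rm loc}$ satisfies
\begin{equation}\label{e:gradsq}
\big\|\one_E|\nabla\phi|^2\big\|_{\sS_n}\lesssim_R\big(\|\phi\|_{L^\infty(U)}+\|\one_U\hH\phi\|_{\sS_n}\big)^2\;.
\end{equation}
Consequently $\bB_n$ is an algebra on which smooth functions act smoothly, uniformly in $n$. If $\zeta\in\bB$ is supported in $E$, then
\begin{equation}\label{e:localprod}
\|\zeta\phi\|_{\bB_n}\lesssim_R\|\zeta\|_{\bB_n}\big(\|\phi\|_{L^\infty(U)}+\|\one_U\hH\phi\|_{\sS_n}\big)\;.
\end{equation}
\end{lem}

\begin{proof}
Let $I^+$ be the union of $I$ and the adjacent cubes $I'$ of the same level. Set
\[
E_I=\mu_I^{-d}\int_{I^+}|\nabla\phi|^2\;,\qquad\sm_I=\max_{I'\subset I^+}\|\hH\phi\|_{\sS(I')}\;.
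\]
In this proof, $C$ is independent of $L$, while $C_L$ may depend on it. Let $J$ run over the children of $I$. On $I^+$, split $\phi$ into $G(\one_{I^+}\hH\phi)$ and a caloric function. Lemma~\ref{lem:potential} and \eqref{e:DGN} give
\begin{equation}\label{e:onestep}
E_J\le CL^{-2\theta_0}E_I+C_L\,\sm_I^2\;.
\end{equation}
The sets $J^+$ have bounded overlap, so $\avg_JE_J\le CL^{-2}E_I$. From \eqref{e:control} we get $\sm_J\le L^{-\theta}\sm_I$ and $\avg_J\sm_J\le CL^{-\gamma}\sm_I$. Hence $\avg_J\sm_J^2\le CL^{-\gamma-\theta}\sm_I^2$.

Choose $L$ so large that
\[
CL^{-2\theta_0}\le\tfrac12L^{-2\theta}\;,\qquad CL^{-2}\le L^{-\gamma}\;,\qquad CL^{-\theta}\le1\;.
\]
Then choose $C'$ with $C_L+C'L^{-2\theta}\le C'L^{-\theta}$. With these choices, $T_I=E_I+C'\sm_I^2$ satisfies both inequalities in \eqref{e:control}. Therefore
\[
\big\||\nabla\phi|^2\big\|_{\sS(I)}\le E_I+C'\sm_I^2\;.
\]
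The same splitting on a fixed enlargement of $I$, together with \eqref{e:DGN}, gives
\begin{equation}\label{e:equiv}
E_I\lesssim e_I(\phi)^2\lesssim\sum_{I'}\big(E_{I'}+\sm_{I'}^2\big)\;,
\end{equation}
where $I'$ runs over boundedly many nearby cubes of the same level. To obtain \eqref{e:gradsq}, apply these bounds at a level $n+j$, with $j=j(R)$ so large that the enlargements of the cubes meeting $E$ lie in $U$.

The identity \eqref{e:chain} and the product rule
\[
\hH(\phi\psi)=\phi\,\hH\psi+\psi\,\hH\phi-\nabla\phi\cdot(a+a^\sT)\nabla\psi
\]
hold by mollification. Together with \eqref{e:gradsq}, they give the algebra property and \eqref{e:localprod}.

We turn to \eqref{e:decay}. For $J\in\dD_m$, iterating \eqref{e:control} gives $\sm_J\lesssim\fr^\theta e_n(\phi)$, and shows that the mean of $\sm_J$ over any cube of $\dD_n$ is $\lesssim\fr^\gamma e_n(\phi)$. This proves the third bound. Iterating \eqref{e:onestep} gives $E_J\lesssim\fr^{2\theta}e_n(\phi)^2$, which proves the first bound by \eqref{e:equiv}. Finally, $\avg_JE_J\lesssim\fr^2E_I$ by bounded overlap, and $\avg_J\sm_J^2\lesssim\fr^{\gamma+\theta}e_n(\phi)^2$. Since $\gamma+\theta>2$, this proves the second bound.
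\end{proof}

\begin{lem}\label{lem:source}
If $L$ is large enough, then for every $u_0\in\cC^\theta(\T^d)$ there is $\fin$ supported in $[t_0-4,t_0]$ with $(G\fin)(t_0,\cdot)=u_0$ and $\|\fin\|_{\sS_n}\lesssim\mu_n^\theta\|u_0\|_{\cC^\theta}$.
\end{lem}

\begin{proof}
Assume $\|u_0\|_{\cC^\theta}=1$. For $j\ge0$, let $v_j$ be the bounded caloric function started from $u_0$ at time $t_0-4^{1-j}$. Take smooth functions $\omega_j(t)$ supported in $\{4^{-1-j}<t_0-t<4^{1-j}\}$, with $|\omega_j'|\lesssim4^j$ and with sum one on $[t_0-1,t_0)$. By \eqref{e:Aronson}, $|v_j-u_0|\lesssim2^{-j\theta}$ on the support of $\omega_j$.

Set $\fin=\sum_j\omega_j'v_j$. Then $|\fin|\lesssim|t-t_0|^{\theta/2-1}$. For $t<t_0$ we have $G\fin=\sum_j\omega_jv_j$, which tends to $u_0$ as $t\uparrow t_0$.

Let $d_I=\inf_{(t,x)\in I}|t-t_0|$ and $T_I=\mu_I^\theta(1+d_I/\mu_I^2)^{\theta/2-1}$. The first inequality in \eqref{e:control} is immediate. Also, $T_I$ is comparable to $\mu_I^{-d}\int_I|t-t_0|^{\theta/2-1}$, with constants depending only on $\theta$. So the mean over the children of $I$ is at most $C(\theta)L^{-2}T_I$, which is at most $L^{-\gamma}T_I$ for large $L$. A multiple of $T$ is thus a control for $\fin$.
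\end{proof}

\section{Decomposition of the Green's function}

Smooth functions of $x$ need not lie in $\bB$. We therefore build cutoffs from caloric coordinates.

\begin{lem}\label{lem:cutoff}
There are $A=A(d,\lambda)\ge2$ and functions $\zeta_{r,w}\in\bB$ with values in $[0,1]$ that equal one on $Q_r(w)$ and are supported in $Q_{Ar}(w)$. They are continuous in $w$ with values in $\bB$, and covariant under translations and scalings. If $r$ is comparable to $\mu_n$, then $\|\zeta_{r,w}\|_{\bB_n}+r^{\theta_0}[\zeta_{r,w}]_{\theta_0}\lesssim1$.
\end{lem}

\begin{proof}
For $w=(t_w,x_w)$ and $t>t_w-4r^2$, let
\[
X(z)=\frac1r\int\Gamma\big(z,(t_w-4r^2,x')\big)\,(x'-x_w)\dd x'\;.
\]
This function is caloric. By \eqref{e:Aronson}, $|X(z)-(x-x_w)/r|_\infty\le C_0(d,\lambda)$ for $|t-t_w|<4r^2$. Set $\zeta_{r,w}=\Theta\big((t-t_w)/r^2,X\big)$, where $\Theta$ is a fixed smooth cutoff that is compactly supported in $(-2,2)\times\R^d$ and equals one on $[-1,1]\times[-C_0-1,C_0+1]^d$. The bounds and the continuity in $w$ follow from the chain rule, \eqref{e:gradsq} and \eqref{e:DGN}.
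\end{proof}

Let $\zeta^*_{r,w}\in\bB^*$ be the adjoint cutoffs. We define
\[
\pi_{n,w}=\frac{\zeta^*_{\mu_n,w}}{\mu_n^{-d-2}\int\zeta^*_{\mu_n,w'}\dd w'}\;,\qquad\bar\zeta_{n,w}=\zeta_{2A\mu_n,w}\;,\qquad K_nf=\mu_n^{-d-2}\int\bar\zeta_{n,w}\,G(\pi_{n,w}f)\dd w\;.
\]
The denominator is at least one and bounded in $\bB_n^*$. So $\pi_{n,w}$ has the properties stated in Section~\ref{sec:setup}.

\begin{lem}\label{lem:kernels}
The operator $G_n=K_{n-1}-K_n$ extends to forms, and \eqref{e:kernels} holds. The second bound in \eqref{e:kernels} also holds for $G-K_n$ on forms supported in a time strip of width $\lesssim\mu_n^2$. The operators $K_n$ and $G_n$ have range $\lesssim\mu_n$, and their bounds hold locally.
\end{lem}

\begin{proof}
The bound on $K_n$ follows from Lemmas~\ref{lem:potential} and~\ref{lem:algebra}. For the other two operators, write
\begin{align*}
G_nf&=(\mu_{n-1}\mu_n)^{-d-2}\iint\big(\bar\zeta_{n-1,w'}-\bar\zeta_{n,w}\big)\,G\big(\pi_{n-1,w'}\pi_{n,w}f\big)\dd w\dd w'\;,\\
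(G-K_n)f&=\mu_n^{-d-2}\int\big(1-\bar\zeta_{n,w}\big)\,G(\pi_{n,w}f)\dd w\;.
\end{align*}
Each integrand has the form $\zeta\,G(\pi f)$, where $\zeta$ vanishes on $Q_{\mu_n}(\supp\pi)$. Let $U$ be the closure of $Q_{\mu_n/4}(\supp\pi)$. For a form $f$ and $z\notin U$, define
\[
H(z)=G(\pi f)(z):=\langle f,\pi\,\Gamma(z,\cdot)\rangle\;.
\]
By \eqref{e:localprod}, $|\langle f,\pi\eta\rangle|\lesssim\mu_n^d\,|f|_n\sup_U|\eta|$ for adjoint caloric $\eta$. By the Hahn--Banach theorem, this functional of $\eta$ is given by a measure on $U$. So $H$ is caloric outside $U$, and $|H(z)|\lesssim\mu_n^d\,|f|_n\sup_U\Gamma(z,\cdot)$.

Now \eqref{e:localprod} and \eqref{e:DGN} bound the local norms of $\zeta H$ by the local suprema of $H$. For $G_n$, only $w$ and $w'$ within distance $\lesssim\mu_n$ of $z$ contribute, and $\Gamma\lesssim\mu_n^{-d}$ on the relevant sets. For $G-K_n$, the point $w$ ranges over a strip of width $\lesssim\mu_n^2$, and the Gaussian in \eqref{e:Aronson} has bounded integral in space. In both cases the bound follows.
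\end{proof}

\section{Preliminaries on caloric functions}

In this appendix we work at unit scale and write $Q_R=Q_R(0)$. Periodicity is not used, so the statements can be rescaled.

\begin{lem}\label{lem:reproduce}
For every $R\ge1$ and $j\ge1$ there is $R'$ with the following property. For every $s\in(0,1]$ there is an operator $\pP\psi=\int p(\cdot,z')\psi(z')\dd z'$ with $\pP1=1$ and
\[
\|\psi-\pP\psi\|_{L^\infty(Q_R)}\lesssim s^{j\theta_0}\|\psi\|_{L^\infty(Q_{R'})}\qquad\text{for $\psi$ caloric on $Q_{R'}$}\;.
\]
The map $z'\mapsto p(\cdot,z')$ is smooth and supported in $Q_{R'}$, and it takes values in the bounded caloric functions on $Q_R$. We have $|p|\lesssim s^{-d-2}$, and the derivatives in $z'$ are bounded by powers of $s^{-1}$.
\end{lem}

\begin{proof}
For $z\in Q_r$ and $\zeta^*=\zeta^*_{2r,0}$, set
\[
k_r(z,\cdot)=\hH^*\big((1-\zeta^*)\Gamma(z,\cdot)\big)=-\Gamma(z,\cdot)\,\hH^*\zeta^*+\nabla\zeta^*\cdot(a+a^\sT)\nabla\Gamma(z,\cdot)\;.
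\]
This function is supported in $Q_{2Ar}\setminus Q_{2r}$ and is bounded in $L^1$. Let $P_r$ be the operator with kernel $k_r$. By the Hahn--Banach argument in Lemma~\ref{lem:kernels}, it maps continuous functions to bounded caloric functions on $Q_r$. Since $\hH^*(\zeta^*\Gamma(z,\cdot))=\delta_z-k_r(z,\cdot)$, we have $P_r\psi=\psi$ on $Q_r$ whenever $\psi$ is caloric on $Q_{2Ar}$.

Let $M_s$ denote convolution with $\rho_{(s)}$. Set $r_1=R$, $r_{i+1}=2Ar_i+2$ and $R'=r_{j+1}$. Define $\pP$ by
\[
1-\pP=(1-P_{r_1}M_s)\cdots(1-P_{r_j}M_s)\;.
\]
If $\psi$ is caloric on $Q_{r_{i+1}}$, then $(1-P_{r_i}M_s)\psi=P_{r_i}(\psi-M_s\psi)$ is caloric on $Q_{r_i}$. By \eqref{e:DGN}, its supremum is $\lesssim s^{\theta_0}\|\psi\|_{L^\infty}$. Iterating gives the error bound, and clearly $\pP1=1$.

After expanding the product, every term of $\pP$ begins with some $P_{r_i}$ and ends with $M_s$. So its kernel is obtained by applying a bounded operator with caloric values to $\rho_{(s)}(\cdot-z')$. This gives the claims on $p$.
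\end{proof}

\begin{lem}\label{lem:gradient}
Let $b\in\cC_c^\infty(Q_R)$ have integral zero. There are $c,\wt c\in\cC_c^\infty(Q_R;\R^d)$, linear in $b$ and bounded by $C(R)\|b\|_{L^\infty}$, such that $\int b\psi=\int(c\cdot\nabla\psi+\wt c\cdot a\nabla\psi)$ for all $\psi$ caloric on $Q_R$.
\end{lem}

\begin{proof}
Fix $\omega\in\cC_c^\infty(-R,R)$ with integral one. For $0\le i\le d$, let
\[
b_i=\omega(x_1)\cdots\omega(x_i)\int b\dd x_1\cdots\mathrm dx_i\;.
\]
Let $c_i$ be the primitive of $b_i-b_{i-1}$ in the variable $x_i$. It has compact support, and $b-b_d=-\div c$. Let $B$ be the primitive of $b_d$ in time. It has compact support because $\int b=0$. Testing the equation for $\psi$ against $B$ gives $\int b_d\psi=\int\nabla B\cdot a\nabla\psi$. So we take $\wt c=\nabla B$.
\end{proof}

\begin{lem}\label{lem:entropy}
Let $U'\Subset U$ be boxes and $j\ge1$. The caloric functions on $U$ that are bounded by one can be covered by $\exp(Cj^{d+3})$ sets of diameter at most $2^{1-j}$ in $L^\infty(U')$.
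\end{lem}

\begin{proof}
Choose boxes $U=U_0\supset U_1\supset\dots\supset U_j=U'$ whose boundaries are separated by $\gtrsim1/j$. Consider a set of caloric functions of diameter at most $r$ in $L^\infty(U_i)$, and subtract one of its members from all of them. By \eqref{e:DGN}, the differences oscillate by at most $r/8$ on balls of radius $c/j$ centred in $U_{i+1}$. The box $U_{i+1}$ is covered by $\lesssim j^{d+2}$ such balls. Record the values at their centres to precision $r/4$. This splits the set into $\exp(Cj^{d+2})$ pieces of diameter at most $r/2$ in $L^\infty(U_{i+1})$. Now repeat $j$ times.
\end{proof}

\section{Convergence of coefficients, and examples}\label{sec:H}

\begin{lem}\label{lem:Hconv}
Let $(a_i,q_i)\to(a,q)$ in $\aA$.
\begin{enumerate}
\item If $\phi_i\conv\phi$ and $\psi_i\conv\psi$, then the gradients and fluxes converge weakly in $L^2_{\rm loc}$, and $\nabla\phi_i\cdot q_i\nabla\psi_i\to\nabla\phi\cdot q\nabla\psi$ vaguely. The adjoint fluxes of convergent test functions converge weakly too.
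\item The cutoffs and the functions $\pi_{n,w}$ converge in the sense of $\conv$. The kernels $p,p^*$ converge locally uniformly. The sources $\fin$ converge in $L^1_{\rm loc}$ if the initial data converge in $\cC^\theta$.
\item The operators $G_n$ preserve $\conv$. So does $G-K_n$ for bounded sequences of forms supported in a fixed time strip, and so does $K_n$ for sequences that are locally bounded in $\sS$, with limit locally in $\sS$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first claim we may take $\psi_i=\phi_i$, by polarisation. The gradients are locally bounded in $L^2$ by \eqref{e:gradsq}. Fix $m$. For $J\in\dD_m$, write $\phi_i=H_{i,J}+v_{i,J}$ on $J^+$, where $v_{i,J}$ is the potential of $\one_{J^+}\hH_i\phi_i$ and $H_{i,J}$ is $a_i$-caloric. Summing over the cubes in a bounded region, Lemma~\ref{lem:potential} and \eqref{e:control} give
\[
\sum_J\int_{J^+}|\nabla v_{i,J}|^2\lesssim\mu_m^{-2}\avg_J\sm_J^2\lesssim\mu_m^{\gamma+\theta-2}=\mu_m^{\theta/2}\;.
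\]
Along a subsequence, each $H_{i,J}$ converges locally uniformly to some $H_J$. By lower semicontinuity, the functions $\phi-H_J$ satisfy the same bound as the $v_{i,J}$. Definition~\ref{d:H} applies to the $H_{i,J}$. Now use a smooth partition of unity subordinate to the sets $J^+$. When tested against a fixed function, every limit point of the flux or of the quadratic term differs from the claimed limit by $\lesssim\mu_m^{\theta/4}$. We let $m\to\infty$.

For the second claim, the $\Gamma_i$ are locally equicontinuous off the diagonal. Any limit point is $a$-caloric in $z$, satisfies \eqref{e:Aronson} and has spatial integral one. By uniqueness of bounded solutions of the Cauchy problem, it equals $\Gamma$. This gives the convergence of the cutoffs, of $\pi_{n,w}$ and of $\fin$. The functions $k_r(z,\cdot)$ in Lemma~\ref{lem:reproduce} are bounded in $L^1$, and they converge as distributions by the first claim. So they converge vaguely, and the kernels $p$ converge. The same argument applies to $p^*$.

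For the third claim, the functions $H(z)=\langle f,\pi\Gamma(z,\cdot)\rangle$ in Lemma~\ref{lem:kernels} converge pointwise. Dominated convergence and the uniform bounds settle $G_n$ and $G-K_n$. Finally, $K_n=G_{n+1}+\dots+G_m+K_m$, and the last term is locally $\lesssim\mu_m^\theta$, uniformly in $i$.
\end{proof}

If $\phi_i$ is $a_i$-caloric, then
\begin{equation}\label{e:divcurl}
\nabla\phi_i\cdot a_i\nabla\phi_i=\div(\phi_i\,a_i\nabla\phi_i)-\tfrac12\d_t\phi_i^2\;.
\end{equation}
So the first condition in Definition~\ref{d:H} implies that the energy densities converge. This proves the remark made after that definition.

\begin{lem}\label{lem:ergodic}
In the setting of Corollary~\ref{cor:ergodic}, $(a_\eps,q_\eps)\to(\bar a,\bar q)$ almost surely.
\end{lem}

\begin{proof}
This is Tartar's method of oscillating test functions, and we recall it briefly. By \cite{BCF}, there are correctors $\chi_j$ such that $x_j+\chi_j$ is $\mathsf a$-caloric on $\R^{1+d}$, and $\nabla\chi_j$ is stationary, square integrable and centred. The same holds for the adjoint operator. Let $X_\eps^j$ and $X_\eps^{*j}$ be the rescaled caloric and adjoint caloric coordinates.

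By the ergodic theorem, their gradients converge weakly to the unit vectors $\mathbf e_j$. Their fluxes converge weakly to constants $\bar a\mathbf e_j$ and $\bar a^*\mathbf e_j$. By \eqref{e:DGN}, after subtracting constants both converge locally uniformly to $x_j$.

We first work inside the open unit cell. Let $\phi_\eps\to\phi$ be caloric, and let $\Sigma$ be a weak limit point of the fluxes, so that $\d_t\phi=\div\Sigma$. Passing to the limit in
\[
\d_t\big(\phi_\eps X_\eps^{*j}\big)=\div\big(X_\eps^{*j}\,a_\eps\nabla\phi_\eps-\phi_\eps\,a_\eps^\sT\nabla X_\eps^{*j}\big)
\]
gives $\Sigma=(\bar a^*)^\sT\nabla\phi$. Taking $\phi_\eps=X_\eps^j$ shows that $(\bar a^*)^\sT=\bar a$. The adjoint statement follows by symmetry. The fluxes are bounded in $L^2_{\rm loc}$ and the cell boundaries have measure zero. So the first condition of Definition~\ref{d:H} holds on every open set.

Let $\omega\ge0$ be a test function inside the cell, and let $p\in\R^d$. Applying \eqref{e:divcurl} to $\phi_\eps-p\cdot X_\eps$ gives
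\[
\limsup_{\eps\to0}\int\omega\,|\nabla\phi_\eps-\Phi_\eps p|^2\lesssim\int\omega\,|\nabla\phi-p|^2\;.
\]
The limit $\phi$ is smooth. Use a fine partition of unity, with $p$ a value of $\nabla\phi$ on each piece, and apply the ergodic theorem to $\Phi^\sT\mathsf q\Phi$. This proves the second condition inside the cell. By \eqref{e:divcurl}, the energy densities converge to an absolutely continuous measure, so no mass concentrates on the cell boundaries. For periodic media, periodic averaging replaces the ergodic theorem.
\end{proof}

Finally we check Assumption~\ref{a:noise} for the standard noises.

\begin{lem}
Let $\xi=(1-\Delta)^{-s/2}W$ with $s<d/2$. If $W$ is spatial white noise, then \eqref{e:noise} holds with $\alpha=2+s-\frac d2$ and $\beta=\min(d,d-2s)$. If $W$ is space-time white noise, it holds with $\alpha=1+s-\frac d2$ and $\beta=2+\min(d,d-2s)$. In particular, after replacing $\alpha$ by $\alpha\wedge1$, Assumption~\ref{a:noise} holds whenever $s\ge0$ and $\alpha>0$.
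\end{lem}

\begin{proof}
The value of $\alpha$ follows by scaling. For Gaussian fields, the maximal correlation can be computed on linear functionals \cite{Janson}. If $f$ is supported in a small spatial ball $B$ of radius $r$, then
\[
|\langle f,k\rangle|\lesssim r^{\frac d2-s}\,\|f\|_{H^{-s}}\max_{j\le|s|+1}r^j\|\nabla^jk\|_{L^\infty(2B)}\;.
\]
This follows by duality and a cutoff if $s\ge0$, and from the Poincar\'e inequality if $s<0$. The kernel $k$ of $(1-\Delta)^{-s}$ satisfies $|\nabla^jk(x)|\lesssim|x|^{2s-d-j}$ away from the origin, and it vanishes there if $s=0$. Applying the estimate in both variables gives
\[
\mathrm{cor}_r(w,w')\lesssim1\wedge\big(r/|x_w-x_{w'}|\big)^{d-2s}\;,
\]
where the distance is taken on the torus. For $s=0$ the correlation vanishes between disjoint balls. In the space-time case it also vanishes when $|t_w-t_{w'}|\ge2r^2$. Averaging over $w'$ gives $\beta$. For $s\ge0$ we obtain $\beta=4-2\alpha$, which is positive and exceeds $4-4\alpha$.
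\end{proof}

\end{document}
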